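\documentclass[final]{siamltex}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\ii{\mathrm{i}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\ran{\mathop{\rm ran}\nolimits}
\def\epsilon{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{Complex Equiangular Lines and Equi-Isoclinic Fusion Frames with a Fixed Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix $0<\alpha<1$, and let $N^{\CC}_\alpha(d)$ be the largest number of lines in $\CC^d$ with
pairwise angle $\arccos\alpha$. The growth of the corresponding real quantity was found by Jiang,
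Tidor, Yao, Zhang, and Zhao. In this paper, we solve the complex problem for every angle. The ratio
$N^{\CC}_\alpha(d)/d$ converges to $2+2/\lceil (1-\alpha)/(2\alpha)\rceil$ if $\alpha\le 1/3$,
to $3$ if $1/3<\alpha\le 1/2$, and to $2$ if $\alpha>1/2$.

We treat complex lines as real planes and study their fusion frame operator. The same method
solves the fixed-angle problem for equi-isoclinic planes in $\RR^d$. It further shows that, for
every fixed $r$ and every fixed angle, the largest number of equi-isoclinic $r$-dimensional
subspaces of $\RR^d$ lies between $(1-o(1))d$ and $(2+o(1))d$.
\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{}{Complex Equiangular Lines with a Fixed Angle}

\section{Introduction}

A family of lines through the origin is equiangular if all pairs of its members meet at the same
angle. Such families, and their analogues for subspaces, occur as extremal objects in frame theory,
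coding theory, and quantum information. A basic question is how large they can be when the angle is
prescribed and the dimension grows.

For real lines the answer is known, and it rests on a translation into graph theory: an inner
product of given modulus is determined by a sign. For complex lines the sign becomes a phase, and for
subspaces it becomes an orthogonal matrix, so there is no longer a graph at hand. We show that suitable
bases of the subspaces supply the missing structure.

\subsection{Equiangular Lines with a Fixed Angle}

Let $N^{\FF}_\alpha(d)$ be the largest number of lines in $\FF^d$ with pairwise angle
$\arccos\alpha$, where $\FF$ is $\RR$ or $\CC$. The study of $N^{\RR}_\alpha(d)$ goes back to
Lemmens and Seidel \cite{LS73a}. Bukh \cite{Buk16} proved that it is $O_\alpha(d)$, and Balla,
Dr\"axler, Keevash, and Sudakov \cite{BDKS18} proved that it is at most $2d-2$ for large $d$.
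Confirming a conjecture of Jiang and Polyanskii \cite{JP20}, Jiang, Tidor, Yao, Zhang, and Zhao
\cite{JTYZZ21} then showed that $N^{\RR}_\alpha(d)/d$ tends to $k/(k-1)$. Here $k$ is the least
number of vertices of a graph with spectral radius exactly $(1-\alpha)/(2\alpha)$, and the limit is
$1$ if there is no such graph.

The corresponding problem over $\CC$ is to find $\lim_{d\to\infty}N^{\CC}_\alpha(d)/d$; see
\cite{Bal21,Zha24}. The closest earlier work we know is that of Balla \cite{Bal21}, who obtained an
upper bound that is linear in $d$, with a constant that grows as $\alpha\to0$. We will prove that
\begin{equation}\label{eq:answer}
\lim_{d\to\infty}\frac{N^{\CC}_\alpha(d)}{d}=
\begin{cases}
2+2\Big/\Big\lceil\dfrac{1-\alpha}{2\alpha}\Big\rceil, & 0<\alpha\le\frac13,\\[2mm]
3, & \frac13<\alpha\le\frac12,\\[1mm]
2, & \frac12<\alpha<1.
\end{cases}
\end{equation}
In particular, the limit is at most $4$, and it exceeds $3$ only for $\alpha=1/3$.

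\subsection{Equi-Isoclinic Subspaces}

In a second paper, Lemmens and Seidel \cite{LS73b} raised the same question for $r$-dimensional
subspaces of $\RR^d$ such that all principal angles between all pairs are equal. These are called
equi-isoclinic. Tight fusion frames of this kind are optimal for transmission with lost packets
\cite{Bod07}. Other notions of equiangular subspaces are studied in \cite{BS19}.

We determine the asymptotic answer for $r=2$ and all angles, and for $r=4,8$ when $1/\alpha$ is an odd
integer. For all remaining parameters we give upper and lower bounds which do not depend on $r$. Their
ratio is at most $2$, and it tends to $1$ as $\alpha\to0$ or $\alpha\to1$.

\subsection{The Approach}

Casazza, Kutyniok, and Li \cite{CKL08}, building on \cite{CK04}, study overlapping subspaces together
with a local frame in each of them. Their fusion frame operator depends on the subspaces only, yet it
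controls the union of the local frames. We use this operator in Section \ref{sec:ei}.

For the upper bounds we pass from global to local information. We show that the fusion frame operator
of a large equi-isoclinic family has exactly $r$ large eigenvalues, while all others are bounded. The
large eigenvalues single out an orthonormal basis in each subspace. With respect to these bases the
family is described by a weighted graph with bounded weighted degrees. The first step of this argument,
which regards the projections as vectors for the trace inner product, follows Balla's method
\cite{Bal21} for lines. We then extend the eigenvalue multiplicity theorem of \cite{JTYZZ21} to
weighted graphs. Deleting a net and counting closed walks is their idea. What has to be added is a
treatment of arbitrarily small weights, which can make the multiplicity linear even in a connected
graph.

For the lower bounds we place local frames in overlapping
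coordinate subspaces. The pattern of the overlaps and the use of Hadamard matrices are taken from
Steiner equiangular tight frames \cite{FMT12} and from the unbiased bases of Wocjan and Beth
\cite{WB05}. In our construction the overlaps contribute small skew-adjoint terms, and a correction in
$O(\sqrt d)$ further dimensions makes all angles exactly equal.

\subsection{Contents}

Section \ref{sec:review} fixes the notation. In Section \ref{sec:ei} we state the main theorems and
analyze the fusion frame operator of an equi-isoclinic family. Section \ref{sec:upper} contains the
upper bounds. The constructions are given in Section \ref{sec:lower}, where the proofs of the main
theorems are completed. The last section describes what remains open.

\section{Review of Fusion Frames and Notation}
\label{sec:review}

Let $W_1,\dots,W_N$ be subspaces of $\FF^d$ with orthogonal projections $\pi_1,\dots,\pi_N$. All
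weights in this paper equal one, so the {\em fusion frame operator} is $S=\sum_i\pi_i$. The family is a
{\em fusion frame} for its span, and its optimal bounds are the extreme nonzero eigenvalues of $S$.

Suppose that each $W_i$ has dimension $r$. Choosing a {\em local orthonormal basis} of $W_i$ is the
same as choosing an isometry $V_i:\FF^r\to\FF^d$ with range $W_i$. The subspaces together with these
bases form a {\em fusion frame system} in the sense of \cite{CKL08}. For every choice of the bases,
\begin{equation}\label{eq:localglobal}
S=\sum_i V_iV_i^*,\qquad
\ip{Sf}{f}=\sum_i\norm{\pi_if}^2=\sum_i\norm{V_i^*f}^2 .
\end{equation}

We write $I$ for an identity matrix, $J$ for a matrix of ones, $e_i$ for the standard basis vectors,
and $\ii$ for the imaginary unit. The operator norm is $\norm{\cdot}$ and the Hilbert--Schmidt norm is
$\norm{\cdot}_2$. Inequalities between self-adjoint matrices refer to the semidefinite order, unless they
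are called entrywise. Eigenvalues are counted with multiplicity, and $B_{\cI}$ is the principal
submatrix of $B$ on the index set $\cI$. Implied constants may depend on $r$ and $\alpha$, but never on
$N$, $d$, or an index.

Besides linear algebra, we need two classical facts. For each prime $q\equiv3\pmod 4$ there is a
Hadamard matrix of order $q+1$, that is, a square $\pm1$ matrix with orthogonal columns \cite{Pal33}.
By the prime number theorem for arithmetic progressions, the ratio of consecutive primes of this form
tends to $1$.

\section{Equi-Isoclinic Fusion Frames}
\label{sec:ei}

After stating our results, we show in this section that a large equi-isoclinic family has a common
$r$-dimensional core. We then use the core to choose the local bases.

\subsection{Definition and Main Results}

We begin with the objects to be counted.

\begin{definition}
Let $0<\alpha<1$. Subspaces $W_1,\dots,W_N$ of $\FF^d$, each of dimension $r$, are
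{\em $\alpha$-equi-isoclinic} if $\pi_i\pi_j\pi_i=\alpha^2\pi_i$ for all $i\ne j$. The largest possible
$N$ is denoted by $N^{\FF}_{r,\alpha}(d)$.
\end{definition}

Equivalently, $\alpha^{-1}V_i^*V_j$ is unitary for all $i\neq j$. The Gram matrix of the projections for
the trace inner product is
\begin{equation}\label{eq:projgram}
[\tr\pi_i\pi_j]_{i,j}=r(1-\alpha^2)I+r\alpha^2J .
\end{equation}
It is invertible, so $N^{\FF}_{r,\alpha}(d)$ is finite. This number is nondecreasing in $d$, and for
$r=1$ it equals $N^{\FF}_\alpha(d)$. A line in $\CC^d$ is a plane in $\RR^{2d}$ with the same orthogonal
projection. Hence
\begin{equation}\label{eq:realify}
N^{\CC}_\alpha(d)\le N^{\RR}_{2,\alpha}(2d).
\end{equation}

Throughout the paper we set
\[
\lambda=\frac{1-\alpha}{2\alpha},\qquad
\kappa=\big\lceil\max\{\lambda,1/\lambda\}\big\rceil .
\]
Our first theorem contains \eqref{eq:answer}.

\begin{theorem}\label{theo:main}
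Let $c(\alpha)=1+1/\kappa$ for $0<\alpha\le1/2$, and let $c(\alpha)=1$ for $1/2<\alpha<1$. Then
\[
\lim_{d\to\infty}\frac{N^{\CC}_\alpha(d)}{d}=2c(\alpha)
\qquad\mbox{and}\qquad
\lim_{d\to\infty}\frac{N^{\RR}_{2,\alpha}(d)}{d}=c(\alpha).
\]
\end{theorem}

The second theorem concerns subspaces of any dimension.

\begin{theorem}\label{theo:general}
For all $r\ge1$ and $0<\alpha<1$,
\[
1\le\liminf_{d\to\infty}\frac{N^{\RR}_{r,\alpha}(d)}{d}
\le\limsup_{d\to\infty}\frac{N^{\RR}_{r,\alpha}(d)}{d}\le1+\frac1\kappa .
\]
If $r\in\{2,4,8\}$ and $1/\alpha$ is an odd integer, then the limit exists and equals $1+1/\kappa$.
\end{theorem}

Two values in \eqref{eq:answer} come from very simple configurations.

\begin{example}\label{exa:simple}
{\rm (a) The vectors $(e_1+e^{2\pi\ii j/3}e_a)/\sqrt2$, where $2\le a\le d$ and $j=0,1,2$, span
$3(d-1)$ equiangular lines in $\CC^d$ with $\alpha=1/2$.

(b) Let $g_1,\dots,g_m$ be the normalized columns of a Hadamard matrix of order $m\ge4$. Take unit
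vectors $z,z'\in\RR^2$ with $\ip{z}{z'}=\sqrt{1-4/m}$. The vectors
\[
\tfrac1{\sqrt3}\big(z,\pm\sqrt2\,e_a\big),\qquad
\tfrac1{\sqrt3}\big(z',\pm\ii\sqrt2\,g_a\big),\qquad 1\le a\le m,
\]
span $4m$ equiangular lines in $\CC^{m+2}$ with $\alpha=1/3$. The two halves interact through small
imaginary terms, which are compensated by moving $z'$ away from $z$. Section \ref{sec:lower} extends
this mechanism to all angles.}
\end{example}

\subsection{Fusion Frame Operator}

From here to the end of Section \ref{sec:upper}, $W_1,\dots,W_N$ are $\alpha$-equi-isoclinic
$r$-dimensional subspaces of $\RR^d$, and $N$ is sufficiently large in terms of $r$ and $\alpha$. Put
$T=S/N$. Then $0\le T\le I$ and $\tr T=r$, and for any choice of local bases
\begin{equation}\label{eq:compress}
V_i^*TV_i=\Big(\alpha^2+\frac{1-\alpha^2}{N}\Big)I .
\end{equation}
Thus the upper fusion frame bound is of order $N$. The next result shows that only $r$ directions are
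responsible for this.

\begin{proposition}\label{prop:core}
Let $E$ be the spectral projection of $T$ for the interval $[\alpha^2/2,1]$. Then $E$ has rank $r$,
$V_i^*EV_i\ge\frac{\alpha^2}{2}I$ for all $i$, and
\begin{equation}\label{eq:bessel}
\sum_i\norm{\pi_iy}^2\le\frac{2r^2}{\alpha^2}\norm{y}^2\quad\mbox{for all }y\in\ker E .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:projgram}, the centered operators $\pi_i-T$ have Gram matrix
$r(1-\alpha^2)(I-J/N)\le rI$. They therefore form a Bessel sequence with bound $r$ for the trace inner
product. Testing against a rank one operator gives
\begin{equation}\label{eq:variance}
\sum_i\ip{(\pi_i-T)y}{x}^2\le r\quad\mbox{for all unit vectors }x,y .
\end{equation}

Let $s$ be the rank of $E$. Since $\tr T=r$, we have $s\le2r/\alpha^2$. From
$T\le E+\frac{\alpha^2}{2}I$ and \eqref{eq:compress} we obtain $V_i^*EV_i\ge\frac{\alpha^2}{2}I$, and
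in particular $s\ge r$. Letting $x$ and $y$ in \eqref{eq:variance} run through an orthonormal basis of
$\ran E$ yields $\sum_i\norm{E(\pi_i-T)E}_2^2\le rs^2$. As $N$ is large, some $i$ satisfies
$\norm{E\pi_iE-ETE}<\alpha^2/2$. Then $E\pi_iE$ is invertible on $\ran E$, so $s\le r$.

Finally, let $y\in\ker E$ be a unit vector. Then $ETy=0$. Letting $x$ in \eqref{eq:variance} run through
an orthonormal basis of $\ran E$ gives $\sum_i\norm{E\pi_iy}^2\le r^2$. Since
\[
\norm{E\pi_iy}^2=\norm{EV_iV_i^*y}^2\ge\frac{\alpha^2}{2}\norm{V_i^*y}^2
=\frac{\alpha^2}{2}\norm{\pi_iy}^2,
\]
the estimate \eqref{eq:bessel} follows.
\end{proof}

\subsection{Choice of the Local Bases}

Fix an isometry $Q:\RR^r\to\RR^d$ with range $\ran E$. By \eqref{eq:localglobal}, we may replace each
$V_i$ by $V_iO_i$ with $O_i$ orthogonal, without affecting $S$ or $E$. Using the polar decomposition,
we do this so that $Z_i=Q^*V_i$ is symmetric and positive definite. These local bases are fixed from
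now on. Define $r\times r$ matrices $A_{ij}$ and maps $F_i:\RR^r\to\ker E$ by
\[
V_i^*V_j=\alpha(I-2A_{ij})\quad(i\ne j),\qquad A_{ii}=0,\qquad
F_i=(2\alpha)^{-1/2}(I-E)V_i .
\]
All subspaces turn out to have almost the same position relative to the core.

\begin{proposition}\label{prop:gauge}
For all $i$ and $j$ we have $Z_i=\sqrt\alpha\,I+O(1/N)$ and
\begin{equation}\label{eq:residual}
F_i^*F_j=\lambda\delta_{ij}I-A_{ij}+O(1/N).
\end{equation}
\end{proposition}

\begin{proof}
Let $T_0=Q^*TQ=\frac1N\sum_iZ_i^2$. By Proposition \ref{prop:core}, the spectra of $T_0$ and of all
$Z_i^2$ lie in $[\alpha^2/2,1]$, and $\norm{T(I-E)}=O(1/N)$. Hence \eqref{eq:compress} gives
$Z_iT_0Z_i=\alpha^2I+O(1/N)$. It follows that $T_0=\alpha^2Z_i^{-2}+O(1/N)$, and after inversion,
\[
Z_i^2=\alpha^2T_0^{-1}+O(1/N).
\]
Averaging over $i$ shows that $T_0=\alpha^2T_0^{-1}+O(1/N)$. Thus every eigenvalue of $T_0$ is
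$\alpha+O(1/N)$. Substituting back, $Z_i^2=\alpha I+O(1/N)$, which proves the first claim. The second
follows from $2\alpha F_i^*F_j=V_i^*V_j-Z_iZ_j$.
\end{proof}

\section{Upper Bounds}
\label{sec:upper}

We now select one vector from each subspace, with the same coordinates in every local basis, and
estimate the dimension of their span. This leads to a multiplicity problem for a weighted graph. We
solve that problem first, and then give a separate argument for planes with $\alpha>1/2$.

\subsection{The Associated Weighted Graph}

Fix a unit vector $x\in\RR^r$, and let $B$ be the $N\times N$ matrix with entries
$b_{ij}=\ip{A_{ij}x}{x}$. It is symmetric with zero diagonal. Since $I-2A_{ij}$ is orthogonal, we have
$A_{ij}+A_{ij}^*=2A_{ij}^*A_{ij}$, and therefore
\begin{equation}\label{eq:square}
b_{ij}=\norm{A_{ij}x}^2 .
\end{equation}
Because of this identity, the bound \eqref{eq:bessel} on sums of squares becomes a bound on degrees.

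\begin{proposition}\label{prop:graph}
The matrix $B$ has the following properties.
\begin{enumerate}
\item[{\rm(i)}] $0\le b_{ij}\le\min\{1,\lambda^2\}+O(1/N)$ for all $i,j$.
\item[{\rm(ii)}] The row sums of $B$ are $O(1)$.
\item[{\rm(iii)}] At most one eigenvalue of $B$ exceeds $\lambda$, and
$N\le d+1+\dim\ker(\lambda I-B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i). We have $\norm{A_{ij}}\le1$, because $I-2A_{ij}$ is orthogonal. By \eqref{eq:residual},
$\norm{F_i}^2=\lambda+O(1/N)$, and hence also $\norm{A_{ij}}\le\lambda+O(1/N)$. Now use
\eqref{eq:square}.

(ii). Fix $j$, and put $y=F_jx\in\ker E$. Then $F_i^*y=(2\alpha)^{-1/2}V_i^*y$. By \eqref{eq:square},
\eqref{eq:residual}, and \eqref{eq:bessel},
\[
\sum_ib_{ij}\le2\sum_i\norm{F_i^*y}^2+O(1/N)
=\frac1\alpha\sum_i\norm{\pi_iy}^2+O(1/N)=O(1).
\]

(iii). The Gram matrix of the vectors $V_ix\in\RR^d$ is exactly
\begin{equation}\label{eq:gram}
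\alpha J+2\alpha(\lambda I-B).
\end{equation}
It is positive semidefinite of rank at most $d$. Hence the quadratic form of $\lambda I-B$ is
nonnegative on the hyperplane $\ker J$, and $\lambda I-B$ has rank at most $d+1$.
\end{proof}

\subsection{Eigenvalue Multiplicity}

The following proposition is our weighted version of the multiplicity theorem of \cite{JTYZZ21}. The
first half of its proof follows their argument.

\begin{proposition}\label{prop:mult}
Fix $\lambda,w>0$, $K\ge1$, and an integer $k\ge2$ with $(k-2)w<\lambda$. Let $B$ be a symmetric
$N\times N$ matrix with zero diagonal, entries in $[0,w]$, and row sums at most $K$. If at most one
eigenvalue of $B$ exceeds $\lambda$, then
\[
\dim\ker(\lambda I-B)\le N/k+o(N)
\]
as $N\to\infty$, uniformly in $B$.
\end{proposition}

\begin{proof}
For $0<\delta\le1$, let $G_\delta$ be the graph whose edges are the pairs with $b_{ij}\ge\delta$. Let
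$\cL_\delta$ be the union of its components with at least $k$ vertices. Choose a maximal family of
disjoint connected $k$-element vertex sets in $G_\delta$, and form $\cR_\delta$ by taking one vertex from
each. Then $|\cR_\delta|\le N/k$. Every vertex of $\cL_\delta$ belongs to a connected $k$-element set,
which by maximality meets the family. So it lies within distance $2k$ of $\cR_\delta$. Put
$\cI=\cI_\delta=\cL_\delta\setminus\cR_\delta$.

We first bound the number of large eigenvalues of $B_{\cI}$. The matrix $M=B+KI$ has nonnegative entries
and satisfies $0\le M\le2KI$. Let $p=4k$ and $\Lambda=\lambda+K$. From each vertex of $\cI$ there is a
closed walk of length $p$ which visits $\cR_\delta$ and uses only loops and edges of $G_\delta$. Its
weight in $M$ is at least $\delta^p$, and it is not counted in $(M_{\cI})^p$. Thus $(M^p)_{\cI}$ is
entrywise at least $(M_{\cI})^p+\delta^pI$. For each positive integer $t$ it follows that
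\[
\tr\big((M_{\cI})^p+\delta^pI\big)^t\le\tr M^{pt}\le N\Lambda^{pt}+(2K)^{pt}.
\]
Choose $\eta=\eta(\delta)$ with $0<\eta<\lambda-(k-2)w$ and $(\Lambda-\eta)^p+\delta^p>\Lambda^p$. The
number of eigenvalues of $B_{\cI}$ above $\lambda-\eta$ is then at most
\[
\frac{N\Lambda^{pt}+(2K)^{pt}}{\big((\Lambda-\eta)^p+\delta^p\big)^t}.
\]
Dividing by $N$ and letting first $N\to\infty$ and then $t\to\infty$, we see that this number is $o(N)$
for each fixed $\delta$.

We now deal with the small weights. Fix $\epsilon>0$, and define
\[
\delta_0=1,\qquad\delta_{s+1}=\min\{\delta_s,\ \epsilon\,\eta(\delta_s)^2/K\}.
\]
The sets $\cL_{\delta_s}$ increase with $s$. Hence there is an $s<\lceil1/\epsilon\rceil$ such that
$\delta=\delta_s$ and $\delta'=\delta_{s+1}$ satisfy
$|\cL_{\delta'}\setminus\cL_\delta|\le\epsilon N$. Only finitely many values of $\delta$ can occur, so
the estimate above holds uniformly. Let $\cJ$ be the union of $\cI=\cI_\delta$ and the complement of
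$\cL_{\delta'}$. It omits at most $N/k+\epsilon N$ vertices. Write
\[
B_{\cJ}=B'+B'',\qquad B'=B_{\cI}\oplus\bigoplus_CB_C,
\]
where $C$ runs through the components of $G_{\delta'}$ with fewer than $k$ vertices.

Each $B_C$ has norm at most $(k-2)w<\lambda-\eta$, so $B'$ has $o(N)$ eigenvalues above
$\lambda-\eta$. Every nonzero entry of $B''$ joins some $C$ to its complement and is therefore less
than $\delta'$. Hence $\norm{B''}_2^2\le\delta'KN\le\epsilon\eta^2N$, and $B''$ has at most
$\epsilon N$ eigenvalues in $[\eta,\infty)$. Consequently, the quadratic form of $\lambda I-B$ is
positive definite on a subspace of $\RR^{\cJ}$ whose codimension in $\RR^N$ is at most
$N/k+2\epsilon N+o(N)$. This subspace meets $\ker(\lambda I-B)$ only in $0$. Since $\epsilon$ was
arbitrary, the claim follows.
\end{proof}

Combining the two propositions gives the general upper bound.

\begin{corollary}\label{coro:upper}
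For all $r$ and $\alpha$, we have $N^{\RR}_{r,\alpha}(d)\le(1+1/\kappa+o(1))d$.
\end{corollary}

\begin{proof}
Since $\lambda/\min\{1,\lambda^2\}=\max\{\lambda,1/\lambda\}>\kappa-1$, we can fix
$w>\min\{1,\lambda^2\}$ with $(\kappa-1)w<\lambda$. By Proposition \ref{prop:graph}, we may apply
Proposition \ref{prop:mult} with $k=\kappa+1$ when $N$ is large. This gives
$N\le d+1+N/(\kappa+1)+o(N)$.
\end{proof}

\subsection{Planes at Small Angles}

For planes with $\alpha>1/2$, almost all degrees are too small to produce the eigenvalue $\lambda$.

\begin{proposition}\label{prop:small}
If $\alpha>1/2$, then $N^{\RR}_{2,\alpha}(d)\le d+O(1)$.
\end{proposition}

\begin{proof}
Here $\lambda<1/2$, so $\norm{A_{ij}}\le\lambda+O(1/N)<1$. The orthogonal matrix $I-2A_{ij}$ thus does
not have the eigenvalue $-1$, and must be a rotation. Hence
\[
A_{ij}=\begin{pmatrix}b_{ij}&-c_{ij}\\ c_{ij}&b_{ij}\end{pmatrix},
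\qquad\tfrac12\norm{A_{ij}}_2^2=\norm{A_{ij}x}^2=b_{ij},
\]
for some real numbers $c_{ij}$.

For symmetric matrices, write $X\lesssim Y$ if $X\le Y+R$ for a symmetric $R$ with $\norm{R}_2=O(1)$.
Let $H$ be the block matrix $\lambda I-[A_{ij}]_{i,j}$. By \eqref{eq:residual}, its entries are within
$O(1/N)$ of those of a Gram matrix, so $0\lesssim H$. Likewise, the Gram matrix of the operators
$F_iF_i^*/\sqrt2$ has entries
\[
\tfrac12\norm{F_i^*F_j}_2^2=\lambda^2\delta_{ij}+b_{ij}+O(1/N),
\]
so $-B\lesssim\lambda^2I$. Let $\widetilde H$ be obtained from $H$ by conjugating every block with
${\rm diag}(1,-1)$, which changes the sign of each $c_{ij}$. Then $0\lesssim\widetilde H$ and
$H+\widetilde H=2(\lambda I-B)\otimes I$. Therefore
\[
0\lesssim H\lesssim\beta I,\qquad\beta=2\lambda(1+\lambda).
\]
By Weyl's monotonicity theorem, the positive parts of $-H$ and of $H-\beta I$ have Hilbert--Schmidt norm
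$O(1)$. Truncating the spectrum of $H$ gives $H=H_0+H_1$ with $0\le H_0\le\beta I$ and
$\norm{H_1}_2=O(1)$.

Put $y_j=e_j\otimes x$ and $\epsilon_j=\norm{H_1y_j}$, so that $\sum_j\epsilon_j^2=O(1)$. Since
$\norm{H_0y_j}^2\le\beta\ip{H_0y_j}{y_j}\le\beta(\lambda+\epsilon_j)$, we obtain
\[
\lambda^2+\sum_ib_{ij}=\norm{Hy_j}^2\le\Big(\sqrt{\beta(\lambda+\epsilon_j)}+\epsilon_j\Big)^2 .
\]
Now $\beta\lambda=2\lambda(\lambda^2+\lambda)<\lambda^2+\lambda$. Hence $\sum_ib_{ij}<\lambda$ for all
but $O(1)$ indices $j$. On the set of these indices $\lambda I-B$ is positive definite. By
\eqref{eq:gram}, the corresponding $N-O(1)$ vectors $V_jx$ are linearly independent in $\RR^d$.
\end{proof}

\section{Construction from Local Frames}
\label{sec:lower}

In this section we build large equi-isoclinic families from many copies of one fixed finite
configuration. We first describe how the copies are fused, and then exhibit the configurations.

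\subsection{Fusion of Local Models}

The fixed configuration consists of $L$ groups of $k$ maps. Within a group, the correct angle is obtained
by adding a common core. Different groups interact only through skew-adjoint terms.

\begin{definition}\label{def:model}
Let $L\ge2$ and $k,n\ge1$. A {\em local model of type $(L,k,n)$} for $\FF$, $r$, $\alpha$ is a family of
linear maps $R_{s,j}:\FF^r\to\FF^n$, where $1\le s\le L$ and $j\in\ZZ_k$, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] There is a function $h$ on $\ZZ_k$ with $R_{s,j}^*R_{s,j'}=h(j'-j)$ for all $s,j,j'$.
Moreover, $h(0)=(1-\alpha)I$, and $I+h(j)/\alpha$ is unitary for $j\ne0$.
\item[{\rm(ii)}] For $s\ne s'$, every matrix $\omega=R_{s,j}^*R_{s',j'}$ is skew-adjoint.
\item[{\rm(iii)}] If $k\ge2$, then the kernel of the block matrix $H=[h(j'-j)]_{j,j'}$ consists of the
vectors $(x,\dots,x)$, $x\in\FF^r$, and the multiset of the $k$ matrices $\omega^*\omega$ obtained in
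{\rm(ii)} by varying $j'$ is the same for all $s\ne s'$ and all $j$.
\end{enumerate}
\end{definition}

A local model has $Lk$ members in dimension $n$. Fusing turns it into an equi-isoclinic family with
asymptotically the same ratio.

\begin{proposition}\label{prop:fuse}
If a local model of type $(L,k,n)$ exists, then
\[
\liminf_{d\to\infty}\frac{N^{\FF}_{r,\alpha}(d)}{d}\ge\frac{Lk}{n}.
\]
\end{proposition}

\begin{proof}
In this proof, implied constants may also depend on the model. Let $q\ge L$ be a large prime with
$q\equiv3\pmod4$, and let $m=q+1$. Normalize a Hadamard matrix of order $m$ so that one row consists of
ones, and call the other rows $f_\xi$, $\xi\in\ZZ_q$. Consider the $Lq$ affine lines
$\ell=\{(\xi,a\xi+b):\xi\in\ZZ_q\}$ in $\ZZ_q^2$ with slopes $a=1,\dots,L$. Every point lies on $L$ of
them, and two lines with different slopes meet in exactly one point. For a point $P$ with first
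coordinate $\xi$, put $f_P=f_\xi$. Then for every line $\ell$,
\begin{equation}\label{eq:hadamard}
\sum_{P\in\ell}f_P(u)f_P(u')=m\delta_{uu'}-1,\qquad1\le u,u'\le m .
\end{equation}

We place a randomly labeled copy of the model at each point $P$. Choose a uniform bijection
$\ell\mapsto s(P,\ell)$ from the lines through $P$ to $\{1,\dots,L\}$, and uniform shifts
$\sigma(P,\ell)\in\ZZ_k$, with all choices independent. Set
$R^P_{\ell,j}=R_{s(P,\ell),\,j+\sigma(P,\ell)}$. Define a matrix $X$ with $r\times r$ blocks, indexed by
the pairs $(\ell,j)$, as follows. If $\ell$ and $\ell'$ have the same slope, including the case
$\ell=\ell'$, let $X_{(\ell,j),(\ell',j')}=\alpha I$. If they have different slopes and meet at $P$, let
\begin{equation}\label{eq:X}
X_{(\ell,j),(\ell',j')}=\big(\alpha^2I-m^{-2}\omega^*\omega\big)^{1/2},\qquad
\omega=(R^P_{\ell,j})^*R^P_{\ell',j'} .
\end{equation}
This is defined for large $m$, and $X$ is self-adjoint by (ii). Let $I\otimes H$ be the block diagonal
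matrix with one copy of $H=[h(j'-j)]_{j,j'}$ for each line. We claim that for some outcome of the random
choices
\begin{equation}\label{eq:psd}
X+\frac1m\,I\otimes H\ge0 .
\end{equation}

All blocks \eqref{eq:X} have the same expectation $\bar X$, and $0\le\bar X\le\alpha I$. If $J'$ denotes
the $0$-$1$ matrix which records equality of slopes, then $J'\ge0$ and
\[
\EE X=J\otimes\bar X+J'\otimes(\alpha I-\bar X)\ge0 .
\]
Put $\Delta=X-\EE X$. Its blocks vanish when the slopes agree. For two different slopes, the
corresponding part $D$ of $\Delta$ is a $q\times q$ array of $kr\times kr$ matrices $D_{\ell\ell'}$.
These have mean zero and norm $O(m^{-2})$, and they are independent because they belong to different
points. In the expansion
\[
\tr(DD^*)^2=\sum_{\ell_1,\ell_2,\ell_3,\ell_4}
\tr D_{\ell_1\ell_2}D_{\ell_3\ell_2}^*D_{\ell_3\ell_4}D_{\ell_1\ell_4}^*,
\]
a term has expectation zero unless $\ell_1=\ell_3$ or $\ell_2=\ell_4$. Hence
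$\EE\norm{D}^4=O(q^3m^{-8})=O(m^{-5})$. There are fewer than $L^2$ pairs of slopes, so we can fix an
outcome with $\norm{\Delta}=O(m^{-5/4})$.

Next, $\Delta$ vanishes on $\ker(I\otimes H)$. For $k=1$ this kernel is trivial. For $k\ge2$, condition
(iii) shows that $\sum_{j'}X_{(\ell,j),(\ell',j')}$ does not depend on the random choices. Thus
$\sum_{j'}\Delta_{(\ell,j),(\ell',j')}=0$, which is what is required by the description of $\ker H$.
On the orthogonal complement of its kernel, the Gram matrix $I\otimes H$ is bounded below by a constant
$\gamma>0$ that does not depend on $m$. Since $\Delta$ is self-adjoint and $\norm{\Delta}\le\gamma/m$
for large $m$, we get $\Delta+\frac1mI\otimes H\ge0$. This proves \eqref{eq:psd}.

By \eqref{eq:psd}, there are maps $Y_{\ell,j}:\FF^r\to\FF^{Lqkr}$ with
\[
Y_{\ell,j}^*Y_{\ell',j'}=X_{(\ell,j),(\ell',j')}+\tfrac1m\delta_{\ell\ell'}\,h(j'-j).
\]
For each line $\ell$, each $1\le u\le m$, and each $j\in\ZZ_k$, define a map from $\FF^r$ to
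$\FF^{Lqkr}\oplus(\FF^{q^2}\otimes\FF^n)$ by
\[
V_{\ell,u,j}\,x=\Big(Y_{\ell,j}x,\ \frac1{\sqrt m}\sum_{P\in\ell}f_P(u)\,e_P\otimes R^P_{\ell,j}x\Big).
\]
We compute $G=V_{\ell,u,j}^*V_{\ell',u',j'}$ in three cases.

If $\ell=\ell'$, then \eqref{eq:hadamard} gives $G=\alpha I+\delta_{uu'}h(j'-j)$. By (i), this is $I$
when $(u,j)=(u',j')$, and it is $\alpha$ times a unitary matrix otherwise.

If $\ell$ and $\ell'$ are distinct and parallel, then $G=\alpha I$.

If they have different slopes, then $G=(\alpha^2I-m^{-2}\omega^*\omega)^{1/2}\pm\omega/m$, with $\omega$
as in \eqref{eq:X}. The first summand is self-adjoint, the second is skew-adjoint, and they commute. Hence
$G^*G=\alpha^2I$.

The maps $V_{\ell,u,j}$ are therefore isometries, and their ranges are $Lkq(q+1)$ subspaces which are
$\alpha$-equi-isoclinic in dimension $nq^2+Lkrq$. Given a large $d$, take the largest admissible prime
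$q$ for which this dimension is at most $d$. Then $nq^2=(1-o(1))d$, and the result follows.
\end{proof}

\subsection{Existence of Local Models}

For complex lines, a single adjustable phase gives a model of the size required by Corollary
\ref{coro:upper}.

\begin{proposition}\label{prop:complexmodel}
Let $\FF=\CC$ and $r=1$. For every $\alpha$ there is a local model of type $(2,1,1)$. For $\alpha<1/2$
there is a local model of type $(2,\kappa+1,\kappa)$.
\end{proposition}

\begin{proof}
For the first claim take $R_{1,0}=\sqrt{1-\alpha}$ and $R_{2,0}=\ii\sqrt{1-\alpha}$.

Now let $\alpha<1/2$, so that $\lambda>1/2$. Put $k=\kappa+1$ and $\zeta=e^{2\pi\ii/k}$. We first
construct $a:\ZZ_k\to\CC$ with $a(0)=0$, $a(-j)=\overline{a(j)}$, and $|1-2a(j)|=1$, such that the real
numbers $\hat a(t)=\sum_ja(j)\zeta^{-jt}$ satisfy
\begin{equation}\label{eq:fourier}
\hat a(0)=\lambda,\qquad\hat a(t)<\lambda\quad(t\ne0).
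\end{equation}
If $k=2$, then $\lambda=1$, and we take $a(1)=1$. If $k\ge3$, then $1/2<\lambda-k+3\le2$, so there is a
$\theta\in[0,\pi/3)$ with $2\cos^2\theta=\lambda-k+3$. Set
\[
a(\pm1)=e^{\pm\ii\theta}\cos\theta,\qquad a(j)=1\quad(j\ne0,\pm1).
\]
Then $1-2a(\pm1)=-e^{\pm2\ii\theta}$ and $\hat a(0)=\lambda$. For $k=3$, the other two values of $\hat a$
are $2\cos\theta\cos(\theta\pm2\pi/3)$. They are less than $2\cos^2\theta=\lambda$, because
$\theta<\pi/3$. For $k\ge4$ and $t\ne0$,
\[
\hat a(t)\le-1+2|a(1)-1|=-1+2\sin\theta<1<\lambda .
\]
This proves \eqref{eq:fourier}.

Let $h(j)=2\alpha(\lambda\delta_{j0}-a(j))$. Then $h(0)=1-\alpha$, and $|1+h(j)/\alpha|=1$ for $j\ne0$.
By \eqref{eq:fourier}, we have $h(j)=\sum_{t\ne0}\mu_t\zeta^{jt}$ with
$\mu_t=2\alpha(\lambda-\hat a(t))/k>0$. In particular, the kernel of the circulant matrix $H$ consists of
the constant vectors. Define vectors in $\CC^{k-1}$ by
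\[
R_{1,j}=\big(\sqrt{\mu_t}\,\zeta^{jt}\big)_{t\ne0},\qquad
R_{2,j}=\big(\ii\sqrt{\mu_{-t}}\,\zeta^{-jt}\big)_{t\ne0}.
\]
Both groups satisfy $R_{s,j}^*R_{s,j'}=h(j'-j)$. Moreover,
\[
R_{1,j}^*R_{2,j'}=\ii\sum_{t\ne0}\sqrt{\mu_t\mu_{-t}}\;\zeta^{-(j+j')t}.
\]
The sum is real, as the substitution $t\mapsto-t$ shows, and it depends only on $j+j'$. This gives (ii)
and the remaining part of (iii).
\end{proof}

For real subspaces, the models come from the classical Hurwitz--Radon matrices.

\begin{proposition}\label{prop:realmodel}
Let $\FF=\RR$. For all $r$ and $\alpha$ there is a local model of type $(2^r,1,2^r)$. If
$r\in\{2,4,8\}$ and $1/\alpha$ is an odd integer, there is a local model of type
$(r,\kappa+1,r\kappa)$.
\end{proposition}

\begin{proof}
For $1\le a\le r$, let
\[
\Gamma_a=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(a-1)}\otimes
\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes
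\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(r-a)} .
\]
These are anticommuting symmetric involutions, so $(\sum_ax_a\Gamma_a)^2=\norm{x}^2I$ for $x\in\RR^r$.
Put $R_{s,0}x=\sqrt{1-\alpha}\,\sum_ax_a\Gamma_ae_s$ for $1\le s\le2^r$. Then
$\ip{R_{s,0}x}{R_{s',0}x}=(1-\alpha)\delta_{ss'}\norm{x}^2$ for all $x$, which gives (i) and (ii).

For the second claim, note that $\lambda=\kappa$ is an integer, and put $k=\kappa+1$. Let
$w_j\in\RR^\kappa$, $j\in\ZZ_k$, be the vertices of a centered regular simplex with
$\norm{w_j}^2=1-\alpha$. Then $\ip{w_j}{w_{j'}}=-2\alpha$ for $j\ne j'$. Let $O_1,\dots,O_r$ be left
multiplication by the standard units of the complex numbers, the quaternions, or the octonions. These
matrices are orthogonal, and $O_s^*O_{s'}$ is skew-symmetric for $s\ne s'$. The maps
$R_{s,j}x=w_j\otimes O_sx$ satisfy
\[
R_{s,j}^*R_{s',j'}=\ip{w_j}{w_{j'}}\,O_s^*O_{s'},
\]
and (i)--(iii) follow.
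\end{proof}

\subsection{Proofs of the Main Results}

It remains to compare the bounds.

\medskip

{\em Proof of Theorem \ref{theo:main}.}
Corollary \ref{coro:upper} and Proposition \ref{prop:small} show that
$\limsup N^{\RR}_{2,\alpha}(d)/d\le c(\alpha)$. In the other direction,
$\liminf N^{\CC}_\alpha(d)/d\ge2c(\alpha)$. This follows from Propositions \ref{prop:fuse} and
\ref{prop:complexmodel} if $\alpha\ne1/2$, and from Example \ref{exa:simple}(a) if $\alpha=1/2$. Together
with \eqref{eq:realify} and monotonicity in $d$, the two estimates give both limits.
\hfill$\square$

\medskip

{\em Proof of Theorem \ref{theo:general}.}
The upper bound is Corollary \ref{coro:upper}. Both lower bounds follow from Propositions
\ref{prop:fuse} and \ref{prop:realmodel}.
\hfill$\square$

\begin{remark}
{\rm For real lines, the limit found in \cite{JTYZZ21} exceeds $1$ only when $\lambda$ is the spectral
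radius of a graph, and hence only for countably many angles. For complex lines, the phase $\theta$ in
Proposition \ref{prop:complexmodel} moves the spectral radius continuously. This is why the arithmetic
condition disappears and \eqref{eq:answer} is a step function. The isolated value at $\alpha=1/3$
corresponds to $k=2$, where no phase is available.}
\end{remark}

\section{Discussion}

We have determined the leading term of the maximal number of complex equiangular lines, and of real
equi-isoclinic planes, for every fixed angle. The fusion frame operator provides local bases in which the
problem becomes one about nonnegative weights. Fusing local frames in overlapping subspaces then shows
that the resulting bounds are attained.

Two questions are not settled here. First, for $r\ge3$ and outside the cases named in Theorem
\ref{theo:general}, we only confine the growth rate of $N^{\RR}_{r,\alpha}(d)$ to the interval
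$[1,1+1/\kappa]$. Further local models would improve the lower bound through Proposition
\ref{prop:fuse}. Second, our error terms are in general only $o(d)$. For real lines, \cite{JTYZZ21} gives
the exact maximum for large $d$ whenever the limit exceeds $1$. It would be interesting to know whether
$N^{\CC}_\alpha(d)=2c(\alpha)d+O_\alpha(1)$ for every $\alpha$.

\end{document}
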